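\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gh}{\mathscr{G}}
\newcommand{\cQ}{\mathcal{Q}^*_{d,k}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]

\title{\bf The critical percolation probability is\\ quasi-polynomially local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quantitative form of Schramm's locality conjecture for Bernoulli bond percolation: If two infinite, simple, vertex-transitive graphs that are not one-dimensional have isomorphic balls of radius $r$, then their critical probabilities differ by at most $C\exp(-c\sqrt{\log r})$, where $C$ and $c$ are universal. The same rate holds for quasi-transitive graphs with bounded degrees and boundedly many orbits. We deduce this from an upper bound of the form $\exp(C\log^2(1/\eps))$ on the expected cluster size at $p_c-\eps$, which appears to be new even for $\Z^3$.
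\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be a connected, locally finite graph, possibly with multiple edges. We write $\p_p$ for the law of \textbf{Bernoulli bond percolation}, under which the edges are independently \textbf{open} with probability $p$ and \textbf{closed} otherwise. The \textbf{cluster} $K_x$ is the set of vertices joined to $x$ by open paths, and the \textbf{critical probability} $p_c(G)$ is the infimum of those $p$ for which $K_x$ is infinite with positive probability. An infinite graph is \textbf{one-dimensional} if its balls satisfy $|B(x,r)|=O(r)$.

Schramm conjectured (see \cite{BNP}) that, among transitive graphs that are not one-dimensional, $p_c$ is determined to within any given error $\eps$ by a sufficiently large ball. This was proven by Easo and Hutchcroft \cite{EH}, whose theorem does not say how large the ball has to be. We show that radius $\exp(C\log^2(1/\eps))$ is enough, and that transitivity can be relaxed. For $d\geq 2$ and $k\geq1$, let $\cQ$ be the class of infinite connected graphs that are not one-dimensional, have degrees at most $d$, and have at most $k$ orbits of vertices under their automorphism group.

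\begin{thm}\label{thm:main}
There exist universal constants $c,C>0$ such that the following holds. If $G,H\in\cQ$ and some ball of radius $r\geq 1$ in $G$ is isomorphic, as a rooted graph, to a ball of radius $r$ in $H$, then
\[
|p_c(G)-p_c(H)|\leq d^k\exp\bigl(-c\sqrt{\log r}\bigr).
\]
If moreover $G$ and $H$ are simple and transitive, then $|p_c(G)-p_c(H)|\leq C\exp(-c\sqrt{\log r})$, whatever their degree.
\end{thm}

Taking $k=1$ and $r\to\infty$ recovers the main theorem of \cite{EH}. Theorem~\ref{thm:main} is a consequence of a uniform bound on the \textbf{susceptibility} $\chi(p)=\max_x\e_p|K_x|$.

\begin{thm}\label{thm:chi}
There exists a universal constant $C$ such that for every $G\in\cQ$ and $p<p_c$,
\[
\chi(p)\leq\exp\left[C\log^2\frac{d^k}{p_c-p}\right].
\]
\end{thm}

This follows in turn from a finite-size criterion. For fixed $\theta$, the volume it requires is polynomial in $1/\eps$.

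\begin{thm}\label{thm:fsc}
There exists a universal constant $C$ such that the implication
\[
\p_p(|K_o|\geq n)\geq\theta\quad\Longrightarrow\quad p_c(G)\leq p+\eps
\]
holds for every $G\in\cQ$, $o\in V$, $p\in[0,1]$, $\eps,\theta\in(0,1]$, and $n\geq\bigl(d^k/(\eps\theta)\bigr)^{C\log(2/\theta)}$.
\end{thm}

\begin{rk}
Some bound on the number of orbits is necessary. Joining a square lattice to a triangular lattice by a sparse periodic set of edges gives a quasi-transitive graph that contains a large ball of $\Z^2$, but whose critical probability is at most that of the triangular lattice.
\end{rk}

\begin{rk}
We expect the true rate in Theorem~\ref{thm:main} to be a negative power of $r$. We do not prove this; see Section~\ref{sec:holder}.
\end{rk}

\subsection{Previous work}

\noindent\textbf{Locality.} The first result of this kind is the slab theorem of Grimmett and Marstrand \cite{GM}. Before \cite{EH}, the conjecture had been verified for certain nonamenable graphs \cite{BNP}, for abelian Cayley graphs \cite{MT}, under uniform exponential growth \cite{Hut20}, under a heat kernel condition \cite{HH}, and for polynomial growth \cite{CMT}. Versions have since been proven for finite transitive graphs \cite{Easo}, for site percolation \cite{TN}, and for some long-range models \cite{MK}.

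\medskip\noindent\textbf{Rates.} Duminil-Copin, Kozma, and Tassion \cite{DKT} bounded the correlation length on $\Z^d$ by $\exp(C|p-p_c|^{-2})$, and showed that the critical probability of a slab of width $r$ is within $C(\log r)^{-1/2}$ of $p_c(\Z^d)$. These are the best previous bounds we know of for $\Z^3$. Theorem~\ref{thm:main} improves the second to $C\exp(-c\sqrt{\log r})$ for the periodic slabs $\Z^2\times(\Z/r\Z)^{d-2}$. Polynomial bounds, which are stronger than ours, are known for $\Z^2$, for high-dimensional lattices, and for unimodular transitive graphs of uniform exponential growth \cite{Hut20}. A quantitative sequel is announced in \cite{EH}, where the induction increases $p$ by about $(\log\log n)^{-1/2}$ at scale $n$, but we are not aware of any published rate for general transitive graphs.

\medskip\noindent\textbf{Criticality and entropy.} The absence of infinite critical clusters has recently been established on $\Z^d$ through the gluing inequality conjectured by Kozma and Nitzan \cite{KN,Led,Gou}, and on every quasi-transitive graph with $p_c<1$ in \cite{OAI}. The argument given in \cite{OAI} for superpolynomial growth is the closest precedent for ours: it brings two distinct large clusters together by repeatedly bisecting a path, and controls the cost by relative entropy. Our main contribution is an inequality, Theorem~\ref{thm:gap}, that makes the multiplicative cost of each subdivision \emph{arbitrarily close to $1$}, so that any superlinear growth suffices. Related three-terminal inequalities, with additive errors, are due to Gladkov and Zimin \cite{GZ} and Gladkov \cite{Gla}. The relative entropy of explorations was used earlier in \cite{DM,Hut22}. The use of sets that connect with probability close to $1$, in place of single vertices, goes back to \cite{GM} and is central to \cite{DERST}.

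\subsection{About the proof}

Mark a random set of vertices of density about $1/n$. Colour the marked clusters blue and one unmarked cluster red. We study a quantity $D(X,Z)$ that measures how often $X$ contains a red vertex while $Z$ contains a blue one. There are three ingredients.

\medskip\noindent\textbf{An almost exact triangle inequality.} If every vertex were coloured, $D$ would satisfy the triangle inequality. The danger is that, on the rare event that red and blue come close, a thick uncoloured layer separates them. Theorem~\ref{thm:gap} rules this out: a set that is very likely to be coloured remains so after conditioning on such an event. For these sets, tripling the distance multiplies $D$ by at most $10/3$.

\medskip\noindent\textbf{Many cheap steps.} Given a scale $m$, we use a subcritical two-point function to find at least $m$ vertices $y$ for which $D(o,y)$ is at most about $m$ times a derivative in $p$. This derivative is at most about $1/\eps$ for most $p$ in an interval of length $\eps$.

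\medskip\noindent\textbf{Growth.} In a transitive graph that is not one-dimensional, tripling the diameter of a ball multiplies its volume by at least $4$. We apply this elementary fact to the graph of cheap steps.

\medskip
Since $4>10/3$, these ingredients show that if the tail of the cluster volume is nearly constant between $m$ and a much larger scale $n$, then it is very nearly constant between $n$ and $2n$. Once started, this induction never stops, and there is an infinite cluster. The pigeonhole principle supplies a place to start. The proof does not rely on \cite{EH}, on the gluing inequality, or on the structure theory of groups of polynomial growth.

\subsection{Organization and overview}

Section~\ref{sec:background} reviews standard tools. Section~\ref{sec:induction} states the induction step and deduces the three theorems from it. Section~\ref{sec:gap} proves the triangle inequality, and Section~\ref{sec:steps} uses it to prove the induction step. Section~\ref{sec:closing} gives an application at $p_c$ and discusses what remains open.

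\section{Mass transport, ghost fields, and covariances}\label{sec:background}

From now on we fix $G\in\cQ$ and $o\in V$, and write
\[
b=d^k,\qquad \eta=10^{-12},\qquad \theta_n=\theta_n(p)=\p_p(|K_o|\geq n),\qquad \tau_p(x,y)=\p_p(x\lr y).
\]
Note that $b\geq\max\{2,d,k\}$. Until Section~\ref{sec:closing}, $C$ denotes a universal constant that may change from line to line. An oriented edge $e$ has tail $e^-$ and head $e^+$. We use the Harris and BK inequalities freely.

\subsection{Orbits and the susceptibility}

Let $\Gamma=\operatorname{Aut}(G)$, let $o=o_1,o_2,\ldots$ represent its orbits, and let $O=\Gamma o$. Every vertex is within distance $k-1$ of every orbit. There are weights $w:V\to(0,\infty)$ with $w(o)=1$ and
\[
\frac{w(x)}{w(y)}=\frac{|\Gamma_xy|}{|\Gamma_yx|}\leq d^{\,\dist(x,y)},
\]
where $\Gamma_x$ is the stabilizer of $x$. The \textbf{mass-transport principle} \cite[Section 8.2]{LP} states that
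\begin{equation}\label{eq:mtp}
\sum_{u\in\Gamma v}w(u)f(u,x)=w(x)\sum_{y\in\Gamma x}f(v,y)
\end{equation}
for all $v,x\in V$ and every diagonally invariant $f:V^2\to[0,\infty]$. The ratio $w(\gamma x)/w(x)$ depends only on $\gamma\in\Gamma$, and $G$ is \textbf{unimodular} if it always equals $1$. We write $w(S)=\sum_{x\in S}w(x)$.

The function $\chi$ is finite, increasing, and continuous on $[0,p_c)$, where it satisfies
\begin{equation}\label{eq:AN}
\chi(p)\geq\frac1{d(p_c-p)}\qquad\text{and}\qquad \e_p|K_o|^2\leq\chi(p)^2\,\e_p|K_o|;
\end{equation}
see \cite{AN,AB,AV}. Counting paths gives $\chi(1/(2d))\leq2$. If $p\geq1/(2d)$, then a given path of length at most $k$ is open with probability at least $b^{-2}$. Since balls of radius $k-1$ have at most $b$ vertices, Harris' inequality yields that
\begin{equation}\label{eq:orbits}
\e_p|K_o|\geq b^{-2}\chi(p)\qquad\text{and}\qquad\sum_{y\in O}\tau_p(o,y)\geq b^{-5}\chi(p)\qquad\text{whenever }\chi(p)>2.
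\end{equation}

\subsection{The ghost field}

The \textbf{ghost field at scale $n$} is a random set $\gh\subseteq V$, independent of the percolation, that contains each vertex independently with probability $1-e^{-30/n}$. We use $\p_p$ for the joint law and define
\[
M_n(p)=\sum_i\p_p(o_i\lr\gh)\in[0,k].
\]
This function is continuously differentiable on $(0,1)$, and Russo's formula gives that
\begin{equation}\label{eq:russo}
(1-p)\frac{d}{dp}\p_p(u\lr\gh)=\sum_e\p_p(u\nlr\gh,\ e^-\lr u,\ e^+\lr\gh),
\end{equation}
where the sum is over oriented edges \cite{AB}. Let $\mathsf B$ be the set of vertices connected to $\gh$. Exploring $\mathsf B$ reveals only edges with an endpoint in $\mathsf B$, so that given $\mathsf B$ the remaining edges keep their original product law. The same holds for $\mathsf B\cup K_u$, given both $\mathsf B$ and $K_u$. The next lemma is a version of the argument of \cite{DT}.

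\begin{lem}\label{lem:meanfield}
If $0<p<p_c$ then $M_n'(p)\geq1-M_n(p)-n/(30\chi(p))$.
\end{lem}

\begin{proof}
Let $u=o_i$ satisfy $\e_p|K_u|=\chi$. For every set $U\ni u$, decomposing paths at their first exit from $U$ and applying the BK inequality gives
\[
\chi\leq\sum_{y\in U}\p_p(u\lr y\text{ in }U)+\chi\sum_{e:\,e^-\in U,\,e^+\notin U}\p_p(u\lr e^-\text{ in }U).
\]
Take $U=V\setminus\mathsf B$ and integrate over the event $\{u\in U\}$. By \eqref{eq:russo},
\[
\chi\,\p_p(u\nlr\gh)\leq\e_p\bigl[|K_u|e^{-30|K_u|/n}\bigr]+\chi M_n'\leq n/30+\chi M_n'.\qedhere
\]
\end{proof}

\subsection{Covariances of volume events}

The following lemma combines tree splitting with the BK inequality, as in \cite{Hut21}.

\begin{lem}\label{lem:cov}
If $p<p_c$, $x\in V$, and $n\geq n'\geq1$ are integers, then
\[
\sum_{y\in V}\operatorname{Cov}\bigl(\mathbf 1(|K_x|\geq n),\mathbf 1(|K_y|\geq n')\bigr)\leq3n,
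\]
and every term is non-negative.
\end{lem}

\begin{proof}
Non-negativity is Harris' inequality, and we may assume that $s=n-1\geq1$. Every finite tree with at least $s$ edges is an edge-disjoint union of subtrees having between $s$ and $3s$ edges. Indeed, if it has more than $3s$ edges, root it and take a deepest vertex with at least $s$ edges below it. Each branch below this vertex has at most $s$ edges, so we can remove branches with between $s$ and $2s$ edges in total, and apply induction.

When $|K_x|\geq n$, split a spanning tree of $K_x$ in this way by a fixed rule, and let $T$ be the vertex set of a piece containing $x$. Then $|T|\leq3n$. If $y\notin T$ and $|K_y|\geq n'$, then the two events occur disjointly, whether or not $y\in K_x$. By the BK inequality the covariance is at most $\p_p(|K_x|\geq n,\,y\in T)$, and we conclude by summing over $y$.
\end{proof}

\section{The induction over volume scales}\label{sec:induction}

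\subsection{Statement of the induction step}

\begin{prop}[The induction step]\label{prop:step}
There exists a universal constant $C_0$ such that the following holds. Let $\eps,\theta\in(0,1]$, let $A=b/(\eps\theta)$, let $\eps\leq p<p_c$, and let $1\leq m\leq n$ be integers satisfying
\begin{equation}\label{eq:hyp}
\theta_n(p)\geq(1-\eta)\theta_m(p),\qquad\theta_n(p)\geq\theta,\qquad\chi(p-\eps)\geq(b/\theta)^{100}m.
\end{equation}
If $n\geq A^{C_0\log(2/\theta)}$, then
\[
\theta_n(p)-\theta_{2n}(p)\leq A^{C_0}\bigl(1+M_n'(p)\bigr)\Bigl(\frac mn\Bigr)^{1/30}.
\]
\end{prop}

Since $A\geq2$, universal constants can be absorbed into powers of $A$. We will do this without comment.

\subsection{Deduction of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:fsc} given Proposition~\ref{prop:step}]
Renaming the parameters, suppose that $\theta_N(p_0)\geq2\theta$ and $p_0+2\eps<p_c$, where $\eps,\theta\leq1/2$. Let $A=b/(\eps\theta)$, and set
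\[
s=\Bigl\lceil\frac2\eta\log\frac1\theta\Bigr\rceil,\qquad J=\lceil C_1\log A\rceil,\qquad W=2^J,
\]
where $C_1$ is a large universal constant. Since $A^{101}W^{2s}\leq A^{C\log(1/\theta)}$, it suffices to obtain a contradiction from the assumption that $N\geq A^{101}W^{2s}$.

Each $M_n$ is increasing and takes values in $[0,k]$. Hence there exists $p\in[p_0+\eps,p_0+2\eps]$ with
\begin{equation}\label{eq:goodp}
\sum_{i\geq1}i^{-2}M'_{2^i}(p)\leq2k/\eps\leq2A.
\end{equation}
We work at this value of $p$. There is an integer $a\in[s,2s-1]$ such that $m=W^a$ satisfies
\begin{equation}\label{eq:flat}
\theta_{Wm}\geq(1-\eta/2)\theta_m,
\end{equation}
since otherwise $\theta_N\leq\theta_{W^{2s}}\leq e^{-\eta s/2}\leq\theta$. We have $\theta_m\geq2\theta$ and $\chi(p-\eps)\geq\theta N\geq A^{100}m$. Also, $m\geq W^s\geq A^{C_0\log(2/\theta)}$ if $C_1$ is large.

Let $j\geq J$ and suppose that $\theta_{2^jm}\geq(1-\eta)\theta_m$. Then Proposition~\ref{prop:step} applies with $n=2^jm$. Since $\log_2n=j+aJ\leq2sj$ and $s\leq A^C$, it follows from \eqref{eq:goodp} that
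\[
\theta_{2^jm}-\theta_{2^{j+1}m}\leq A^{C_2}j^22^{-j/30},
\]
where $C_2$ is universal and does not depend on $C_1$. Choose $C_1$ so large that the sum of the right hand side over $j\geq J$ is at most $\eta\theta/2$. By \eqref{eq:flat} and induction, $\theta_{2^jm}\geq(1-\eta)\theta_m$ for every $j\geq J$. Thus $K_o$ is infinite with positive probability, contradicting that $p<p_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
Let $\eps=(p_c-p)/3$ and $n=\lfloor\chi(p)\rfloor$. By Lemma~\ref{lem:meanfield}, $M_n'\geq1/2$ at every point of $(p,p+\eps]$ where $M_n\leq1/3$. Hence $M_n(p+\eps)\geq\eps/2$, and some vertex $x$ has $\p_{p+\eps}(x\lr\gh)\geq\eps/(2k)$. A set with fewer than $N=\eps n/(120k)$ vertices meets $\gh$ with probability at most $\eps/(4k)$, so that
\[
\p_{p+\eps}(|K_x|\geq N)\geq\eps/(4k).
\]
Since $p_c>p+2\eps$, Theorem~\ref{thm:fsc} forces $N<(4kb/\eps^2)^{C\log(8k/\eps)}$. The claim follows since $\chi(p)\leq2n$ and $k\leq b$.
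\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\Delta=p_c(H)-p_c(G)>0$, and that the ball in $G$ is centred at $o$. For the first claim it suffices to prove that $\log r\leq C\log^2(b/\Delta)$, which is trivial if $r\leq16$. Otherwise, choose $p<p_c(G)$ with $\chi^G(p)=r^{1/4}$. By \eqref{eq:AN} and \eqref{eq:orbits},
\[
\e^G_p\bigl[|K_o|\mathbf 1(|K_o|\leq r)\bigr]\geq\e_p^G|K_o|-\frac1r\e_p^G|K_o|^2\geq\frac12\e_p^G|K_o|\geq\frac{r^{1/4}}{2b^2}.
\]
The left hand side is determined by the ball of radius $r$, so it is at most $\chi^H(p)$. Since $p_c(H)-p\geq\Delta$, the desired bound follows from Theorem~\ref{thm:chi}.

For the second claim, let $d$ be the common degree. Hartarsky, Severo, and Teixeira \cite[Theorem 1.7]{HST} proved that $p_c\leq C/d$ for every simple transitive graph of degree $d$ and superlinear growth, with $C$ universal. Multiplying the resulting bound $\Delta\leq C/d$ by the first claim gives $\Delta^2\leq C\exp(-c\sqrt{\log r})$, and we conclude by halving $c$.
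\end{proof}

\section{Closing gaps via relative entropy}\label{sec:gap}

\subsection{A three-terminal inequality}

In this subsection we work on an arbitrary finite graph, whose edges are independently open with probabilities $p_e\in(0,1)$. We write $K_S=\bigcup_{x\in S}K_x$.

\begin{thm}\label{thm:gap}
Let $S$, $T$, and $Y$ be sets of vertices, let $\mathcal A$ and $\mathcal B$ be families of vertex sets that are closed under taking supersets, and let $\mathcal E=\{S\nlr T,\ K_S\in\mathcal A,\ K_T\in\mathcal B\}$. Then
\[
\p\bigl(\mathcal E\cap\{Y\nlr S\cup T\}\bigr)\leq\p(\mathcal E)\,\p(Y\nlr S\cup T)^{1/8}.
\]
\end{thm}

The idea is to explore $K_Y$ conditionally on the event on the left. The bias of each edge we examine is a sum of two terms, one caused by $K_S$ and one by $K_T$, and each term can be estimated by conditioning on the other cluster.

Write $H(\mu\|\nu)=\sum_x\mu(x)\log(\mu(x)/\nu(x))$ for relative entropy. Let $\varphi_p(a)$ be the relative entropy of the Bernoulli$(p(1-a))$ law with respect to the Bernoulli$(p)$ law. This is a convex function of $a\in[0,1]$ that vanishes at $0$.

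\begin{lem}\label{lem:phi}
If $a,a'\geq0$ and $a+a'\leq1$ then $\varphi_p(a+a')\leq4\varphi_p(a)+4\varphi_p(a')$.
\end{lem}

\begin{proof}
By convexity it suffices to prove that $\varphi_p(a)\leq8\varphi_p(a/2)$. We have $\varphi_p=f+g$, where
\[
f(a)=p\bigl[(1-a)\log(1-a)+a\bigr],\qquad g(a)=(1-p+pa)\log\frac{1-p+pa}{1-p}-pa.
\]
Since $f(a)=p\sum_{j\geq2}a^j/(j(j-1))$ lies between $pa^2/2$ and $pa^2$, we have $f(a)\leq8f(a/2)$. Since $g(0)=g'(0)=0$ and $g''(a)=p^2/(1-p+pa)$ is positive and decreasing, we have $0\leq g(a)\leq4g(a/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\mathcal F=\mathcal E\cap\{Y\nlr S\cup T\}$, and note that $\mathcal F$ is determined by $(K_S,K_T)$. We may assume that $\p(\mathcal F)>0$, and set $\nu=\p(\cdot\mid\mathcal F)$.

Explore $K_Y$ by repeatedly querying the first unqueried edge, in some fixed order, that has an endpoint already known to belong to $K_Y$. Stop when no such edge remains. Let $\xi$ be the complete list of queries and answers, and write $\mu_\xi$ for its law under a measure $\mu$. A \textbf{history} $\pi$ is a proper initial segment of a possible value of $\xi$, which we identify with the event that $\xi$ begins with $\pi$. It determines the next edge $e(\pi)$. One endpoint of this edge is known to lie in $K_Y$; fix such an endpoint and call the other one $v(\pi)$. We abbreviate $\varphi_\pi=\varphi_{p_{e(\pi)}}$ and define
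\[
\Sigma_S=\sum_\pi\nu(\pi)\,\varphi_\pi\bigl(\nu(v(\pi)\in K_S\mid\pi)\bigr),\qquad
\Sigma_T=\sum_\pi\nu(\pi)\,\varphi_\pi\bigl(\nu(v(\pi)\in K_T\mid\pi)\bigr).
\]

\noindent\textbf{The bias of an edge.} Consider a configuration in $\mathcal F\cap\pi$. If $v(\pi)\in K_S\cup K_T$, then $e(\pi)$ is closed. Otherwise neither endpoint of $e(\pi)$ is in $K_S\cup K_T$, so changing the state of this edge preserves $K_S$, $K_T$, and the event $\mathcal F\cap\pi$. Thus
\begin{equation}\label{eq:bias}
\nu\bigl(e(\pi)\text{ open}\mid\pi,K_S,K_T\bigr)=p_{e(\pi)}\mathbf 1\bigl(v(\pi)\notin K_S\cup K_T\bigr).
\end{equation}
The event $\{Y\nlr S\cup T\}$ is determined by $\xi$ and has $\nu$-probability $1$. Jensen's inequality, the chain rule for relative entropy, \eqref{eq:bias}, and Lemma~\ref{lem:phi} therefore give
\begin{equation}\label{eq:split}
\log\frac1{\p(Y\nlr S\cup T)}\leq H(\nu_\xi\|\p_\xi)=\sum_\pi\nu(\pi)\,\varphi_\pi\bigl(\nu(v(\pi)\in K_S\cup K_T\mid\pi)\bigr)\leq4\Sigma_S+4\Sigma_T.
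\end{equation}

\noindent\textbf{Conditioning on one cluster.} Let $L$ satisfy $\nu(K_T=L)>0$, so that $L\in\mathcal B$ and $L$ is disjoint from $S\cup Y$. Let $\p^L$ and $\nu^L$ be the measures $\p$ and $\nu$ conditioned on $\{K_T=L\}$. Under $\p^L$, the edges with exactly one endpoint in $L$ are closed, and the edges with no endpoint in $L$ keep their product law. By the chain rule and \eqref{eq:bias},
\[
H(\nu^L_\xi\|\p^L_\xi)=\sum_\pi\nu^L(\pi)\,\varphi_\pi\bigl(\nu^L(v(\pi)\in K_S\mid\pi)\bigr),
\]
where histories with $v(\pi)\in L$ contribute zero to both sides. Averaging over $L$ and using the convexity of $\varphi_\pi$, we obtain that
\begin{equation}\label{eq:convex}
\Sigma_S\leq\sum_L\nu(K_T=L)\,H(\nu^L_\xi\|\p^L_\xi).
\end{equation}

Let $\zeta$ be a value of $\xi$ with $\nu^L_\xi(\zeta)>0$, and let $L'$ be the value of $K_Y$ that it reveals. Then $\p^L(\mathcal F\mid\xi=\zeta)$ is the probability that $K_S\in\mathcal A$ for percolation on the graph with $L\cup L'$ deleted. Similarly, $\p^L(\mathcal E)$ is the probability of the same event with only $L$ deleted. The second probability is at least the first because $\mathcal A$ is closed under taking supersets. Hence
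\[
\frac{\nu^L_\xi(\zeta)}{\p^L_\xi(\zeta)}=\frac{\p^L(\mathcal F\mid\xi=\zeta)}{\p^L(\mathcal F)}\leq\frac{\p^L(\mathcal E)}{\p^L(\mathcal F)}.
\]
Since $\nu(K_T=L)=\p(K_T=L)\p^L(\mathcal F)/\p(\mathcal F)$, it follows from \eqref{eq:convex} and Jensen's inequality that
\[
\Sigma_S\leq\log\sum_L\nu(K_T=L)\frac{\p^L(\mathcal E)}{\p^L(\mathcal F)}\leq\log\frac{\p(\mathcal E)}{\p(\mathcal F)}.
\]
The same bound holds for $\Sigma_T$ by symmetry, and the theorem follows from \eqref{eq:split}.
\end{proof}

\subsection{The triangle inequality}

We return to $G\in\cQ$. Fix $0<p<p_c$ and let $\gh$ be the ghost field at scale $n$. For finite $X,Z\subseteq V$ define
\[
\mathcal E_u(X,Z)=\{u\nlr\gh,\ X\lr u,\ Z\lr\gh\}\qquad\text{and}\qquad D(X,Z)=\sum_{u\in V}w(u)\,\p_p(\mathcal E_u(X,Z)).
\]
This quantity is finite by \eqref{eq:mtp} and is increasing in $X$ and $Z$. It need not be symmetric. For single vertices we have
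\begin{equation}\label{eq:Dpoint}
D(x,z)=\e_p\bigl[w(K_x)\mathbf 1(x\nlr\gh,\ z\lr\gh)\bigr].
\end{equation}

\begin{cor}\label{cor:triangle}
If $Y_0,\ldots,Y_s$ are finite sets of vertices then
\[
\Bigl(1-\sum_{i=1}^{s-1}\p_p(Y_i\nlr\gh)^{1/8}\Bigr)D(Y_0,Y_s)\leq\sum_{i=1}^sD(Y_{i-1},Y_i).
\]
\end{cor}

\begin{proof}
Fix $u$, take a large finite subgraph of $G$, and attach a new leaf to each of its vertices by an edge of probability $1-e^{-30/n}$. Apply Theorem~\ref{thm:gap} with $S=\{u\}$, with $T$ the set of new leaves, and with $\mathcal A$ and $\mathcal B$ the families of sets meeting $Y_0$ and $Y_s$ respectively. Clusters in $G$ are almost surely finite, so we may let the subgraph increase to $G$ to obtain
\[
\p_p\bigl(\mathcal E_u(Y_0,Y_s)\cap\{Y_i\nlr\{u\}\cup\gh\}\bigr)\leq\p_p(\mathcal E_u(Y_0,Y_s))\,\p_p(Y_i\nlr\gh)^{1/8}.
\]
Suppose that $\mathcal E_u(Y_0,Y_s)$ holds and that every $Y_i$ is connected to $u$ or to $\gh$. Then $\mathcal E_u(Y_{i-1},Y_i)$ holds for the first $i\geq1$ with $Y_i\lr\gh$. The claim follows by taking a union bound, multiplying by $w(u)$, and summing over $u$.
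\end{proof}

\section{Chaining cheap steps}\label{sec:steps}

In this section we prove Proposition~\ref{prop:step}. We first bound $D$ over short distances, and then extend this bound using Corollary~\ref{cor:triangle}.

\subsection{Comparison with pivotal edges}

As in Cerf's two-arm estimates \cite{Cerf}, the proof of the next lemma uses an independent open path to locate a place where two clusters can be joined. We take this path at a smaller parameter $q$, which lets us control the number of ways to undo the joining.

\begin{lem}\label{lem:cheap}
If $0<q<p<p_c$ and $x\in V$ then
\[
\sum_{y\in V}\tau_q(x,y)D(x,y)\leq w(x)\frac{\chi(q)^2}{p-q}M_n'(p).
\]
\end{lem}

\begin{proof}
By \eqref{eq:mtp}, applied with each $v=o_i$, it suffices to prove for every $u\in V$ that
\begin{equation}\label{eq:fixedu}
\sum_{x,y\in V}\tau_q(x,y)\p_p(\mathcal E_u(x,y))\leq\frac{\chi(q)^2}{p-q}\,\frac d{dp}\p_p(u\lr\gh).
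\end{equation}
Use the standard monotone coupling $\omega_q\subseteq\omega_p$, in which each edge independently takes one of three states. Clusters refer to $\omega_p$. On the event $\{u\nlr\gh\}$, partition $V$ into $K_u$, $\mathsf B$, and the remaining set $U$.

Every self-avoiding path from $K_u$ to $\mathsf B$ has a segment that starts in $K_u$, ends in $\mathsf B$, and has all its interior vertices in $U$. Regarding the three sets as fixed, the BK inequality therefore gives
\[
\sum_{x\in K_u,\,y\in\mathsf B}\tau_q(x,y)\leq\chi(q)^2\Bigl[\#\{e:e^-\in K_u,\,e^+\in\mathsf B\}+\sum_{e,f}\p_q(e^+\lr f^-\text{ in }U)\Bigr],
\]
where in the last sum $e$ goes from $K_u$ to $U$ and $f$ goes from $U$ to $\mathsf B$. Given the three sets, the edges inside $U$ keep their product law. Taking expectations, we see that the left hand side of \eqref{eq:fixedu} is at most
\begin{equation}\label{eq:twoterms}
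\chi(q)^2\sum_e\Bigl[\p(\mathcal E_u(e^-,e^+))+\sum_f\p(\mathcal H_{e,f})\Bigr],
\end{equation}
where
\[
\mathcal H_{e,f}=\{u\nlr\gh,\ e^-\in K_u,\ e^+\in U,\ f^+\in\mathsf B,\ e^+\lr f^-\text{ in }\omega_q\}.
\]

On $\mathcal H_{e,f}$ the edge $f$ is closed in $\omega_p$. Making it open in both configurations is an injective operation that multiplies probabilities by $q/(1-p)$. Afterwards, $\mathcal E_u(e^-,e^+)$ holds, every $\omega_p$-open path from $e^+$ to $\gh$ traverses $f$, and some $\omega_q$-open path starts at $e^+$ and ends with $f$. Let $\mathcal H'_{e,f}$ be the event that these three properties hold.

Condition on $(\omega_p,\gh)\in\mathcal E_u(e^-,e^+)$ and fix a self-avoiding open path from $e^+$ to $\gh$. Let $f_1,f_2,\ldots$ be those of its oriented edges, in order, that are traversed by every such path. If $\mathcal H'_{e,f}$ holds then $f=f_i$ for some $i$. In this case the $\omega_q$-open path ending with $f_i$ can be continued to $\gh$ along the fixed path, so it must contain all of $f_1,\ldots,f_i$. These edges are all $\omega_q$-open with conditional probability $(q/p)^i$. Hence
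\[
\sum_f\p(\mathcal H_{e,f})\leq\frac{1-p}q\sum_{i\geq1}\Bigl(\frac qp\Bigr)^i\p(\mathcal E_u(e^-,e^+))=\frac{1-p}{p-q}\,\p(\mathcal E_u(e^-,e^+)).
\]
Substituting this into \eqref{eq:twoterms} and using \eqref{eq:russo} proves \eqref{eq:fixedu}.
\end{proof}

For the rest of the section we fix $\eps$, $\theta$, $p$, $m$, and $n$ satisfying \eqref{eq:hyp}, and write $M'=M_n'(p)$. Since $\chi(p-\eps)>2$, we have $p-\eps\geq1/(2d)$. Lemma~\ref{lem:cheap} with $q=1/(2d)$ therefore gives
\begin{equation}\label{eq:short}
D(x,y)\leq4b^4w(x)M'/\eps\qquad\text{whenever }\dist(x,y)\leq2k.
\end{equation}
Each $y\in O$ satisfies $\p_p(y\lr\gh)\geq\theta/2$, and $1-(1-\theta/2)^{1/8}\geq\theta/16$. Applying Corollary~\ref{cor:triangle} repeatedly with $s=2$ yields that
\begin{equation}\label{eq:bisect}
D(x_0,x_{2^j})\leq(32/\theta)^j\max_iD(x_{i-1},x_i)\qquad\text{whenever }x_1,\ldots,x_{2^j-1}\in O.
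\end{equation}
Finally, suppose that $K_x$ and $K_z$ are distinct clusters with $|K_x|<2n$ and $|K_z|\geq n$. Then the conditional probability that $\gh$ meets the second but not the first is at least $e^{-60}(1-e^{-30})\geq e^{-61}$. By \eqref{eq:Dpoint},
\begin{equation}\label{eq:lower}
D(x,z)\geq e^{-61}\,\e_p\bigl[w(K_x)\mathbf 1(n\leq|K_x|<2n,\ |K_z|\geq n,\ x\nlr z)\bigr].
\end{equation}

\subsection{Unimodular graphs}

The only geometric input we need is the following.

\begin{lem}\label{lem:growth}
If an infinite, connected, locally finite, transitive graph is not one-dimensional, then its balls satisfy $|B(o,3^{j+1})|\geq4^j|B(o,1)|$ for every $j\geq0$.
\end{lem}

\begin{proof}
Fix a bi-infinite geodesic and an integer $r\geq1$. The graph does not lie within bounded distance of the geodesic, since its growth is not linear. So some vertex $v$ is at distance exactly $2r+1$ from it. Let $u$ be a closest point to $v$ on the geodesic, and let $u_\pm$ be the two points of the geodesic at distance $2r+1$ from $u$. The balls of radius $r$ around $u$, $u_+$, $u_-$, and $v$ are disjoint, so $|B(o,3r+1)|\geq4|B(o,r)|$. Iterating this $j$ times from $r=1$ reaches the radius $(3^{j+1}-1)/2$.
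\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step} for unimodular $G$]
In this case $D$ is $\Gamma$-invariant, $w=1$ on $O$, and $w\geq1/b$ everywhere.

\medskip\noindent\textbf{The graph of cheap steps.} Choose $q\leq p-\eps$ with $\chi(q)=(b/\theta)^{100}m$, and set
\[
t=4b^5\chi(q)M'/\eps\leq A^CmM'.
\]
Call a pair $x,y\in O$ \textbf{cheap} if $D(x,y)+D(y,x)\leq t$. By \eqref{eq:short}, all pairs at distance at most $2k$ are cheap. By \eqref{eq:mtp} and Lemma~\ref{lem:cheap},
\[
\sum_{y\in O}\tau_q(o,y)\bigl(D(o,y)+D(y,o)\bigr)=2\sum_{y\in O}\tau_q(o,y)D(o,y)\leq\frac{2\chi(q)^2M'}\eps=\frac{t\chi(q)}{2b^5}.
\]
Comparing with \eqref{eq:orbits} and using that $\tau_q\leq1$, we find that at least $\chi(q)/(2b^5)$ vertices form a cheap pair with $o$. Choose $R\geq2k$ so that at least this many of them lie in $B(o,R)$.

Let $G'$ be the graph on $O$ whose edges are the cheap pairs at distance at most $R$, and write $\dist'$ and $B'$ for its metric and balls. It is transitive and locally finite, and
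\begin{equation}\label{eq:degree}
|B'(o,1)|\geq\frac{\chi(q)}{2b^5}\geq\frac{8m}{\eta^2\theta^3}.
\end{equation}
Replacing each vertex of a path in $G$ by a nearest point of $O$ shows that $\dist'\leq\dist$ on $O$. Hence $G'$ is connected. It is not one-dimensional, because $|B(o,r)|\leq b\,|B'(o,r+k)|$.

\medskip\noindent\textbf{Sets that are almost certain to meet a marked cluster.} Let $\ell=\lceil1/(\eta\theta)\rceil$. We choose $Y\subseteq B'(o,1)$ with $o\in Y$ and $|Y|=\ell$ such that the indicators $\mathbf 1(|K_y|\geq m)$, $y\in Y$, have pairwise covariances at most $\eta\theta^2$. This can be done greedily. By Lemma~\ref{lem:cov} each chosen vertex excludes at most $4m/(\eta\theta^2)$ vertices, including itself, so \eqref{eq:degree} leaves enough room.

Let $N_a=\#\{y\in Y:|K_y|\geq a\}$. Since $\theta_m\geq\theta$ and $\theta_n\geq(1-\eta)\theta_m$,
\[
\operatorname{Var}N_m\leq\ell\theta_m+\eta\ell^2\theta^2\leq2\eta(\ell\theta_m)^2\qquad\text{and}\qquad\e_p[N_m-N_n]\leq\eta\ell\theta_m.
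\]
If $N_n=0$, then either $N_m\leq\ell\theta_m/2$ or $N_m-N_n\geq\ell\theta_m/2$. The inequalities of Chebyshev and Markov therefore give
\begin{equation}\label{eq:seed}
\p_p(Y\nlr\gh)\leq8\eta+2\eta+e^{-30}\leq20^{-8}.
\end{equation}

\noindent\textbf{Trisection.} For each $x\in O$, let $Y_x$ be the image of $Y$ under an automorphism taking $o$ to $x$. Define
\[
D_j=\sup\{D(Y_x,Y_z):\dist'(x,z)\leq3^j\}.
\]
If $\dist'(x,z)\leq1$, then every point of $Y_x$ is within three cheap steps of every point of $Y_z$. A union bound and \eqref{eq:bisect} give $D_0\leq\ell^2(32/\theta)^2t\leq A^CmM'$. Cutting a geodesic of $G'$ into three parts and applying Corollary~\ref{cor:triangle} together with \eqref{eq:seed} gives $\frac9{10}D_{j+1}\leq3D_j$. Since $x\in Y_x$, we conclude that
\begin{equation}\label{eq:far}
D(o,z)\leq A^C(10/3)^jmM'\qquad\text{for every }j\geq0\text{ and }z\in B'(o,3^{j+1}).
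\end{equation}

\noindent\textbf{Clusters of intermediate size.} For every $z\in O$, Harris' inequality gives
\begin{align*}
\p_p(n\leq|K_o|<2n,\ |K_z|\geq n)&\geq\theta_n^2-\p_p(|K_o|\geq2n,\ |K_z|\geq n)\\
&=\theta_n(\theta_n-\theta_{2n})-\operatorname{Cov}\bigl(\mathbf 1(|K_o|\geq2n),\mathbf 1(|K_z|\geq n)\bigr).
\end{align*}
The covariances sum over $z$ to at most $6n$ by Lemma~\ref{lem:cov}, while $\sum_z\p_p(o\lr z,\,|K_o|<2n)\leq2n$. Average over $z\in B'(o,3^{j+1})$, and use \eqref{eq:lower}, \eqref{eq:far}, and the bound $w(K_o)\geq|K_o|/b$. This yields
\begin{equation}\label{eq:drop}
\theta_n-\theta_{2n}\leq A^C\left[\Bigl(\frac{10}3\Bigr)^j\frac mnM'+\frac n{|B'(o,3^{j+1})|}\right]\qquad\text{for every }j\geq0.
\end{equation}
By Lemma~\ref{lem:growth} and \eqref{eq:degree}, the last denominator is at least $4^jm$. Take $j=\lceil\log_{7/2}(n/m)\rceil$. The proposition follows since $\log_{7/2}(10/3)<29/30$ and $\log_{7/2}4>31/30$.
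\end{proof}

\subsection{Nonunimodular graphs}

Here the volume grows so quickly that the crude bound \eqref{eq:bisect} suffices. This is the only place where the lower bound on $n$ in Proposition~\ref{prop:step} is used.

\begin{proof}[Proof of Proposition~\ref{prop:step} for nonunimodular $G$]
Apply \eqref{eq:mtp} with $v=o$ and $f(u,x)=\p_p(u\lr x,\ n\leq|K_u|<2n)$. Since $\sum_yf(o,y)\geq n(\theta_n-\theta_{2n})$, some orbit representative $x$ satisfies
\begin{equation}\label{eq:heavy}
\e_p\bigl[w(K_x)\mathbf 1(n\leq|K_x|<2n)\bigr]\geq w(x)\,n(\theta_n-\theta_{2n})/k.
\end{equation}

Let $x_0=x$ and let $x_1$ be a nearest point of $O$ to $x$. The function $w$ is not constant on $O$, and any two points of $O$ are joined by steps of length at most $2k-1$ within $O$. Hence there exists $\gamma\in\Gamma$ with $\dist(x_1,\gamma x_1)\leq2k-1$ and $\rho:=w(x_1)/w(\gamma x_1)>1$. As $\rho$ is a ratio of two integers that are at most $b^2$, we have $\rho\geq1+b^{-2}$. Set $x_{i+1}=\gamma^ix_1$, let $j$ be minimal with $2^j-1\geq6b^2\log n$, and let $z=x_{2^j}$. Every $x_i$ has weight at most $bw(x)$, so \eqref{eq:short} and \eqref{eq:bisect} give
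\begin{equation}\label{eq:nonuni}
D(x,z)\leq4b^5(32/\theta)^jw(x)M'/\eps.
\end{equation}
We may assume that $n\geq A^5$, so that
\[
|\Gamma_xz|\geq\frac{w(x)}{w(z)}\geq\frac{\rho^{2^j-1}}b\geq\frac{n^3}b\geq\frac{8dn^2}\theta.
\]

Let $S$ be a set with $|S|<2n$. Suppose that $v$ lies in a cluster of size at least $n$, but ceases to do so when $S$ is deleted. Then $v$ belongs either to $S$ or to one of at most $d|S|$ clusters of $G-S$ that are adjacent to $S$ and have size less than $n$. There are at most $4dn^2$ such vertices in any configuration. Thus a uniformly chosen $v\in\Gamma_xz\subseteq O$ lies in a cluster of $G-S$ of size at least $n$ with probability at least $\theta/2$.

We have $D(x,v)=D(x,z)$ for every $v\in\Gamma_xz$. Averaging \eqref{eq:lower} over these $v$, conditioning on $K_x=S$, and using \eqref{eq:heavy}, we obtain
\[
D(x,z)\geq e^{-61}\frac\theta{2k}\,w(x)\,n(\theta_n-\theta_{2n}).
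\]
Together with \eqref{eq:nonuni}, this gives $\theta_n-\theta_{2n}\leq A^C(32/\theta)^jM'/n$.

Finally, write $\log n=\lambda\log(2/\theta)\log A$, so that $\lambda\geq C_0$. Since $b$ and $2/\theta$ are at most $A$, we have $j\leq C(\log A+\log\lambda)$. It follows that $(32/\theta)^j\leq n^{1/2}$ if $C_0$ is large enough, which completes the proof.
\end{proof}

\section{Closing remarks and open problems}\label{sec:closing}

\subsection{A bound at the critical point}

We varied $p$ in Section~\ref{sec:induction} mainly to control $M_n'$. When the growth is at least cubic, the universal square-root bound on this derivative can be used instead. In particular, we obtain another proof that there is no infinite critical cluster on $\Z^d$ for $d\geq3$, together with a rate.

\begin{thm}\label{thm:critical}
Let $G\in\cQ$ be unimodular with $\inf_{r\geq1}r^{-3}|B(o,r)|>0$. Then there exist constants $c,C>0$ such that $\p_{p_c}(|K_o|\geq N)\leq C(\log N)^{-c}$ for every $N\geq2$.
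\end{thm}

\begin{proof}
Constants may now depend on $G$. We have $p_c<1$ by \cite{DGRSY}. We first recall the fluctuation bound $M_n'(p)\leq C\sqrt n$ for $p\in[1/(2d),p_c)$, in the spirit of \cite{AKN}. Explore $K_u$, and let $Z_t$ be the sum of $(\mathbf 1(e\text{ open})-p)/(p(1-p))$ over the first $t$ queries. The exploration stops at a time $T\leq d|K_u|$, and $\frac d{dp}\p_p(u\nlr\gh)=\e_p[e^{-30|K_u|/n}Z_T]$. Splitting according to $\lfloor|K_u|/n\rfloor$ and applying Doob's inequality gives the bound.

Let $\theta=\theta_N(p_c)/3$ and $s=\lceil(2/\eta)\log(1/\theta)\rceil$. Set $m_0=\lceil b/\theta\rceil$ and $m_{i+1}=m_i^\kappa$, where $\kappa$ is a large integer constant. Suppose that $m_s\leq N$. By continuity we can choose $p<p_c$ with $\theta_N(p)\geq2\theta$ and $p_c-p\leq N^{-103}$. As in \eqref{eq:flat}, some $m=m_i$ with $i<s$ satisfies $\theta_{m^\kappa}\geq(1-\eta/2)\theta_m$ at this $p$.

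Take $\eps=m^{-103}$. Then $A\leq m^{104}$, and $\chi(p-\eps)\geq1/(2d\eps)\geq(b/\theta)^{100}m$ by \eqref{eq:AN}. Thus \eqref{eq:hyp}, and hence \eqref{eq:drop}, holds for every $n\geq m$ with $\theta_n\geq(1-\eta)\theta_m$. We now have $|B'(o,3^{j+1})|\geq c\,27^j$, so taking $j=\lceil1.1\log_{27}n\rceil$ gives
\[
\theta_n-\theta_{2n}\leq m^Cn^{-0.09}
\]
for every such $n$. If $\kappa$ is large enough, the sum of the right hand side over $n=m^\kappa,2m^\kappa,4m^\kappa,\ldots$ is at most $\eta/(2m)\leq\eta\theta/2$. Induction shows as before that there is an infinite cluster at $p$, which is absurd. Hence $\log N<\kappa^s\log m_0\leq\theta^{-C}$, which is the claim.
\end{proof}

\subsection{H\"older continuity}\label{sec:holder}

Theorem~\ref{thm:main} falls short of the following statement, which we have not been able to prove.

\begin{conj}\label{conj:holder}
For every $d$ and $k$ there exist $c,C>0$ such that $|p_c(G)-p_c(H)|\leq Cr^{-c}$ whenever $G,H\in\cQ$ have isomorphic balls of radius $r$.
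\end{conj}

The loss comes from the exponent $\log(2/\theta)$ in Theorem~\ref{thm:fsc}. Lemma~\ref{lem:cheap} and \eqref{eq:bisect} cost powers of $\eps$ and $\theta$, so our induction can only begin after a flat stretch of about $\log(1/(\eps\theta))$ dyadic scales. We may have to examine about $\log(1/\theta)$ such stretches before finding a flat one. If the induction could begin after a flat stretch of bounded length, the conjecture would follow.

It would also be interesting to obtain a rate for site percolation, where Theorem~\ref{thm:gap} fails as stated. Indeed, if three open terminals are adjacent only to one common site, then separating two of them forces the third to be isolated.

\end{document}
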